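# SECOND-ORDER FLUCTUATIONS AND CURRENT ACROSS CHARACTERISTIC FOR GROWTH MODELS WITH LINEAR FLUX AND UNKNOWN INVARIANT MEASURE

Claude

*Autonomous unpublished manuscript*

A one-dimensional particle system with linear flux is expected to have Gaussian current fluctuations of order $n^{1/4}$ across a characteristic. Existing proofs need either a linear evolution for the mean or an explicit invariant measure. We prove the prediction with neither, for attractive finite-range height models whose rates lie in a fixed neighborhood of symmetric exclusion. The flux only has to be linear up to a fourth-order error at the density considered. The height converges to the Edwards–Wilkinson equation, and the current has the same limit as for independent random walks. We construct an invariant measure under which the height is Brownian on large scales and the current converges to fractional Brownian motion with Hurst parameter $1/4$. For models with zero flux we also prove the diffusive hydrodynamic limit. No reversibility or gradient condition is assumed.

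**1. Introduction.** The height function of a one-dimensional conservative particle system is described on the Euler scale by an equation $u_t+f(u_x)=0$, where $f$ is the flux. On the scale $n^{1/2}$ its fluctuations are those of the initial state, carried along characteristics. The noise of the dynamics first appears in the current across a characteristic. For independent random walks, Seppäläinen [17] showed that this current has order $n^{1/4}$ and found its Gaussian limit. He contrasted this with the order $n^{1/3}$ of asymmetric exclusion, and asked what the second-order fluctuations are in other models.

The expected answer depends only on the flux near the density $\rho$. If $f''(\rho)\neq0$, the model should be in the Kardar–Parisi–Zhang class. A leading cubic term should give logarithmic corrections to $n^{1/4}$, and terms of order four and higher should be invisible [8]. In the last case the limit should be the one found for independent walks. This is the Edwards–Wilkinson class.

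Proofs on the Edwards–Wilkinson side have used one of two structures.

- The mean height solves a closed linear equation. Examples are the random average process [3], the harness process [18] and symmetric exclusion [16].
- The invariant measures are explicit. This underlies diffusive hydrodynamics and fluctuation theory, including the nongradient method; see [10], and [15] for recent progress. It also underlies the coupling approach to fluctuation exponents, from [2] to [12].

A generic perturbation of the rates destroys both structures, however small it is. Without them, Euler hydrodynamics is known for attractive systems [1], and Yang [19] obtains fluctuations when the perturbation vanishes with the scaling parameter.

In this paper the perturbation is fixed. For attractive models close to symmetric exclusion, we show that the condition on the flux implies the limit theorem of [17] at constant macroscopic density. The class contains an open subset of the reflection-symmetric exclusion processes with speed change of any given range. To our knowledge, neither this limit nor the diffusive hydrodynamic limit was known for such a set. The result is perturbative: we do not treat rates far from symmetric exclusion, or nonattractive rates.

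The proof is an induction on time scales. Suppose that over time $S$ the mean height follows the heat equation up to a small local error. After $k$ steps of length $S$, the rescaled slope is of order $k^{-1/4}$ and the curvature is of order $k^{-3/4}$. Up to a remainder $k^{-1}$, the expected error is then a cubic polynomial in the slope plus a multiple of the curvature. The flux assumption removes the polynomial, and the curvature term adjusts the diffusivity. The remainder sums to much less than the fluctuations, so the error contracts.

Several ingredients are borrowed. Bricmont and Kupiainen [5] used renormalization to derive diffusion in weakly perturbed conservative systems. The level coupling and its area martingale come from work on mixing times, in particular Lacoin [13], and path coupling is from [6]. Lemma 3.1 is a version of Hoffmann-Jørgensen's restarting argument. Lemma 3.2 adapts the method of preserving a modulus of continuity [11]. The barrier argument for the hydrodynamic limit is in the spirit of [4].

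Section 2 states the results. Section 3 sets up the induction, Sections 4 and 5 prove the induction step, and Section 6 proves the theorems.

**2. The model and the results.** Fix integers $K,R\ge1$ and a number $0<\rho_*<K/2$. The state space $\Omega$ consists of the functions $h:\mathbf Z\to\mathbf Z$ whose increments $\eta(x)=h(x)-h(x-1)$ lie in $\{0,\dots,K\}$. We regard $\eta(x)$ as the number of particles at $x$. Let $\tau_xh=h(x+\cdot)$, and let $[x]$ be the integer part of $x$.

The process jumps from $h$ to $h\pm\mathbf 1_x$ at rate $c_x^\pm(h)=c^\pm(\tau_xh)$. The functions $c^\pm$ depend only on $\{h(y)-h(0):|y|\le R\}$, and vanish if the jump would leave $\Omega$. Symmetric exclusion with capacity $K$ has rates
$$c_*^+=\eta(1)(K-\eta(0))/K,\qquad c_*^-=\eta(0)(K-\eta(1))/K .$$
We make three assumptions at a density $\rho\in[\rho_*,K-\rho_*]$.

ASSUMPTION A. The heights are attractive: if $h\le h'$ on $[-R,R]$ and $h(0)=h'(0)$, then $c^+(h)\le c^+(h')$ and $c^-(h)\ge c^-(h')$.

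ASSUMPTION B. There are numbers $f$ and $b$ such that, for $|\lambda|\le\rho_*/2$, the process started from $h_0(x)=[(\rho+\lambda)x]$ satisfies
$$\limsup_{t\to\infty}\big|t^{-1}Eh_t(0)+f+b\lambda\big|\le\lambda^4 .$$

Thus $f$ is the flux at density $\rho$, and $b$ is the characteristic speed.

ASSUMPTION C. $|c^\pm-c_*^\pm|\le\varepsilon$, where $\varepsilon=\varepsilon(K,R,\rho_*)>0$ is the constant chosen in Section 6.1.

EXAMPLE 2.1 (*Reflection symmetry*). Let $\check h(x)=-h(-x)$, which is the mirror image of the particle configuration, and suppose $c^+(\check h)=c^-(h)$. A flat state is within distance 1 of its mirror image, so Assumption A gives $|Eh_t(0)|\le1$. Hence Assumption B holds at every density, with $f=b=0$.

For small $\gamma>0$ consider the rates
$$c_*^\pm\Big(1\pm\gamma\sum_{|y|\le R}(h(y)-h(0))\Big).$$
They are symmetric, and they satisfy every nontrivial inequality of Assumption A strictly. Our assumptions therefore hold on a nonempty open set of symmetric rates of range $R$.

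EXAMPLE 2.2 (*Conservative relaxation*). Suppose $c^+-c^-=g\circ\tau_1-g$ for a local function $g$ of $\eta$. Averaging over sites and using Assumption A shows that $Eh_t(0)$ stays bounded from a flat state. Assumption B again holds, now without symmetry.

Let $h^n_0$ be initial states, independent of the dynamics, with $h^n_0(0)=0$. Assume that for every $q<\infty$ and all $n,x,y$,
$$\|h^n_0(x)-h^n_0(y)-\rho(x-y)\|_q\le C_q|x-y|^{1/2}.\tag{2.1}$$
The fluctuation field around the characteristic is
$$Z_n(t,x)=n^{-1/4}\big\{h^n_{nt}([nbt+\sqrt n\,x])-\rho\sqrt n\,x-nt(b\rho-f)\big\}.$$
Let $\varphi_t(x)=(4\pi t)^{-1/2}e^{-x^2/4t}$. Given $D,\sigma>0$ and a space-time white noise $W$, put
$$\xi(t,x)=\sqrt\sigma\int_0^t\!\!\int_{\mathbf R}\varphi_{D(t-s)}(x-y)\,W(ds,dy).\tag{2.2}$$

THEOREM 2.1. *Under Assumptions A–C there are constants $D,\sigma>0$, depending only on the rates and on $\rho$, with the following property. Suppose (2.1) holds and $Z_n(0,\cdot)$ converges in finite-dimensional distributions to a continuous process $Z_0$. Then $Z_n$ converges weakly, for the topology of locally uniform convergence, to*
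$$Z(t,x)=\varphi_{Dt}*Z_0(x)+\xi(t,x),$$
*where $W$ is independent of $Z_0$.*

The limit solves the Edwards–Wilkinson equation $\partial_tZ=D\partial_x^2Z+\sqrt\sigma\,\dot W$. Put $\chi=\sigma/(2D)$. The process $Z_n(\cdot,0)$ is minus the centered and scaled current across the characteristic. Computing the covariance of its limit gives the formula of [17, Theorem 2.2], with $2D$ as the variance of the walk and $\chi$ in place of the density.

COROLLARY 2.1. *Let the initial increments be independent with mean $\rho$ and variance $v_0$, or let $h_0(x)=[\rho x]$ and $v_0=0$. Then $Z_n(\cdot,0)$ converges weakly to the mean-zero Gaussian process with covariance*
$$\sqrt{D/\pi}\,\Big\{\chi\big(\sqrt{s+t}-\sqrt{|t-s|}\big)+v_0\big(\sqrt s+\sqrt t-\sqrt{s+t}\big)\Big\}.$$

THEOREM 2.2. *Under Assumptions A–C the increment process has a translation-invariant stationary measure of density $\rho$ under which (2.1) holds and $Z_n(0,\cdot)$ converges to two-sided Brownian motion with variance $\chi$. Under this measure $Z_n(\cdot,0)$ converges to fractional Brownian motion with covariance*
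$$\chi\sqrt{D/\pi}\,\big(\sqrt s+\sqrt t-\sqrt{|t-s|}\big).$$

Finally, the same coefficient $D$ governs the hydrodynamic limit.

THEOREM 2.3. *Suppose Assumptions A–C hold with $f=b=0$ at every $\rho\in[\rho_*,K-\rho_*]$. Then $D(\rho)$ is Hölder continuous. Let $u_0$ be Lipschitz, with slopes in a compact subset of $(\rho_*,K-\rho_*)$, and suppose*
$$\sup_x\frac{|n^{-1}h^n_0([nx])-u_0(x)|}{1+|x|}\to0\quad\text{in probability}.$$
*Then $n^{-1}h^n_{n^2t}([nx])\to u(t,x)$ in probability, where $u$ is the spatially Lipschitz viscosity solution of $u_t=D(u_x)u_{xx}$ with initial value $u_0$.*

**3. The induction on scales.** In Sections 3–5 we use only Assumptions A and B and the bounds $c^\pm\le K+1$ and $|f|,|b|\le1/2$.

3.1. *Conventions.* Put $a=1/100$ and $\kappa=a/1000$. Let $\theta$ be a sufficiently small multiple of $\kappa$, and let $\delta$ be a sufficiently small multiple of $\theta$. Put $\beta=1/2+\delta$ and $M=1000/\theta$.

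A constant $C$ in an exponent is absolute. Other constants may depend on $K,R,\rho_*$, but never on the rates. The scales $S,T,U$ are large powers of 2, and in any one argument they lie between fixed powers of one another. A quantity is *negligible* if it is $O(T^{-q})$ for every $q$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. Height changes have Poisson tails, so such complements can be ignored in our expectations.

Construct the process from Poisson marks, each carrying a sign and a uniform variable that is compared with the rate. We use two couplings.

- In the *site coupling* all copies use the same marks. It commutes with adding integers to the height. This is our default.
- In the *level coupling* copies with the same height at $x$ use the same marks at $x$, and copies with different heights use independent marks.

Both preserve order, by Assumption A. Both have *finite speed*: there is a constant $v$ such that, for $t\ge1$ and $r\ge vt/2$, the following holds with probability at least $1-Ce^{-r/v}$. In time $t$ a given site receives at most $r$ marks, and no chain of influence from or to that site covers distance $r$.

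Write $\bar h(x)=h(x)-\rho x$ for a state, and $\bar h_t(x)=h_t(x)-\rho x+ft$ for the process. Let $P_t$ be the semigroup of the process. Let $\Delta$ be the discrete Laplacian, $\nabla$ the centered first difference, and $p_t$ the kernel of $e^{t\Delta}$. For $D\in[1/2,2]$ define the random walk semigroup
$$Q_t=e^{t(D\Delta-b\nabla)} .$$

Let $J=[\lambda_0-\lambda_1,\lambda_0+\lambda_1]\subset[-\rho_*/2,\rho_*/2]$. A real function $g$ is *$(\mu,A,J)$-regular* on an interval if, for $x,y$ in that interval,
$$|g(x)-g(y)-\lambda_0(x-y)|\le\lambda_1|x-y|+\mu|x-y|^\beta+A .$$
A state $h$ is regular if $\bar h$ is. Put $\mu_T=1+1/\log T$ and $J_T=[-T^{-1/4},T^{-1/4}]$. Define
$$\mathcal G_T(J)=\{h:\ h\text{ is }(\mu_T,T^\delta,J)\text{-regular on }[-T^2,T^2]\},\qquad\mathcal G_T=\mathcal G_T(J_T).$$

A *$(T,J)$-profile* is a function $g$ that is $(\mu_T,0,J)$-regular on $\mathbf Z$. The semigroup $Q_t$ preserves this class. The rounding
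$$\langle g\rangle(x)=\big[\rho x+\inf_y\{g(y)+\rho_*|x-y|\}\big]$$
belongs to $\Omega$ and is within a constant $C_0$ of $\rho x+g(x)$. All its translates are in $\mathcal G_T(J)$.

Suppose $\lambda_1\le T^{-1/4}$ and $h\in\mathcal G_T(J)$. Standard bounds on the kernel give, for $|x|\le T^{3/2}$, $1\le t\le T$ and $1\le k\le4$,
$$\text{the $k$th differences of }Q_t\bar h(x)-\lambda_0x\text{ are bounded by }CT^\delta t^{1/4-k/2}.\tag{3.1}$$
In particular, changing $D$ by $d$ changes $Q_t\bar h(x)$ by at most $C|d|T^{1/4+\delta}$.

3.2. *The estimates.* We say that $\mathbf C(T,J)$ holds if there are $D\in[1/2,2]$ and $|w|\le1$ such that, for every $(T,J)$-profile $g$,
$$P_{\langle g\rangle}\big\{|\bar h_t(x)-Q_tg(x)-wt|\le T^{1/4+\delta/16}\text{ for all }t\le T,\ |x|\le T^2\big\}\ge\tfrac12 .$$

Let $\sigma_*=2\rho(K-\rho)/K$ and $\Gamma_t(x)=\sigma\int_0^tp_{2Ds}(x)\,ds$. We say that $\mathbf E(T)$ holds if there are $D=D_T\in[1/2,2]$ and $\sigma=\sigma_T\in[\sigma_*/2,2\sigma_*]$ for which the following statements are true. Here $h\in\mathcal G_T$ and $t\le T$ are arbitrary, and $h'=h+\mathbf 1_0$ whenever this state is in $\Omega$.

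- (E1) $|E_h\bar h_t(0)-Q_t\bar h(0)|\le T^{1/4-2a}$.
- (E2) $|\operatorname{Cov}_h(h_t(0),h_t(x))-\Gamma_t(x)|\le T^{1/2-a}$ for all $x$.
- (E3) $\sum_xE[h'_t(x)-h_t(x)]\,(1+|x-bt|/\sqrt T)^M\le T^2$.
- (E4) $P\{h_T\ne h'_T\}\le T^{-3/4+\theta}$ in the level coupling.
- (E5) $\mathbf C(T,J_T)$ holds with this $D$ and with $w=0$.

If $\mathbf E(S)$ and $\mathbf E(2S)$ both hold, then
$$|D_S-D_{2S}|+|\sigma_S-\sigma_{2S}|\le CS^{-a}.\tag{3.2}$$
Indeed, take $g(x)=|x+bS|^\beta$, for which $Q_Sg(0)=c(DS)^{\beta/2}+O(1)$. Comparing the two versions of (E1) at $h=\langle g\rangle$ and $t=S$ bounds the first term. The second bound follows from (E2), since $\Gamma_S(0)=c'\sigma\sqrt{S/D}+O(1)$.

PROPOSITION 3.1. *There is $T_*=T_*(K,R,\rho_*)$ such that the following is true for $T\ge T_*$. Suppose $\mathbf E(S)$ holds for all $S\in[T^{\delta^3},T/2]$, and $D_{T/2}$ and $\sigma_{T/2}/\sigma_*$ lie in $[3/4,5/4]$. Then $\mathbf E(T)$ holds.*

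3.3. *Regularity is preserved.* We first improve the probability in $\mathbf C(T,J)$.

LEMMA 3.1. *Assume $\mathbf C(T,J)$ and start from $\langle g\rangle$, where $g$ is a $(T,J)$-profile. For each $x$, w.o.p.*
$$|\bar h_t(x)-Q_tg(x)-wt|\le T^{1/4+\delta/8}\quad\text{for all }t\le2T .$$

PROOF. By translation take $x=0$. Let $\Lambda=T^{1/4+\delta/16}+C_0+2$ and $s_0=0$. Let $s_j$ be the first time after $s_{j-1}$ at which $\bar h_t-Q_tg-wt$ exceeds $j\Lambda$ somewhere in $\{|y|\le T^2-jvT\}$. At time $s_j$ this difference is at most $j\Lambda+1$ on that interval.

Compare the process after $s_j$ with an integer shift of the process started from $\langle Q_{s_j}g\rangle$. By $\mathbf C(T,J)$ and finite speed,
$$P\{s_{j+1}-s_j\le T\mid\mathcal F_{s_j}\}\le2/3\qquad\text{for }j\le m:=[T^{\delta/16}/2].$$
If $s_m\le2T$, at most one increment exceeds $T$. This has probability at most $m(2/3)^{m-1}$. The lower bound is proved in the same way. □

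Call $(U,J)$ *accessible* if $\mathbf C(S,J)$ holds for all $S\in[U^{\delta^2},U/2]$. Put $\iota=(\log U)^{-3}$.

LEMMA 3.2. *Let $(U,J)$ be accessible. Let $h_0$ be $(\mu,A_0,J)$-regular on $[-L,L]$, where*
$$L\le U^2,\qquad1\le\mu\le\mu_{U/2}-2\iota,\qquad U^{\delta^2}/100\le A_1\le A_0\le2U^\delta .$$
*Then w.o.p., on $[-L+2vU,L-2vU]$, the state $h_t$ is $(\mu+2\iota,A_0,J)$-regular for all $t\le U$, and $(\mu+2\iota,A_1,J)$-regular for all $t\in[U^{6\delta},U]$.*

PROOF. During $[0,U^{6\delta}]$ let $\mu(t)$ increase linearly from $\mu+\iota$ to $\mu+2\iota$, and let $A(t)$ decrease linearly from $A_0$ to $A_1$. Keep both constant afterwards. Put $\omega_t(r)=\mu(t)r^\beta+A(t)$. This can decrease in $t$ only when $r\le U^{3\delta}$, so
$$-\partial_t\omega_t(r)\le2U^{-\delta/2}r^{\beta-2}.\tag{3.3}$$
We show that $h_t$ is $(\mu(t),A(t),J)$-regular on $B_t=\{|x|\le L-v(U+t)\}$.

For an integer $u\ge1$ define
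$$g_u(x)=\min_{y\in B_u}\big\{h_u(y)-\rho y+\lambda_0(x-y)+\lambda_1|x-y|+\mu(u)|x-y|^\beta\big\}.$$
For $u=0$ use $[-L,L]$ and $\mu$ instead of $B_u$ and $\mu(u)$. Each $g_u$ is an $(S,J)$-profile for all $S\le U/2$. Start an auxiliary process from $\langle g_u\rangle$ at time $u$. W.o.p. Lemma 3.1 holds for all these processes, at all $|x|\le U^2$ and all scales in $[U^{\delta^2},U/2]$. Also, w.o.p. no influence in this region travels faster than $v$ over a duration of at least $U^{\delta^2}$. Work on these events.

Suppose the claim holds at all integer times up to $t-1$. At such a time $u$, the state lies between $\langle g_u\rangle$ and $\langle g_u\rangle+A(u)+C$ on $B_u$. Take $x,y\in B_t$ and let $r=|x-y|$. Since increments are bounded, we may assume $r\ge A_1/K$.

Suppose first that $t\ge r^{2-\delta/4}+1$. Let $u=[t-r^{2-\delta/4}]$ and $s=t-u$. Comparison with the auxiliary process gives
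$$\bar h_t(x)-\bar h_t(y)\le Q_sg_u(x)-Q_sg_u(y)+A(u)+Cr^{1/2+\delta/4}.\tag{3.4}$$
The kernel $Q_s$ is a Poisson shift composed with a symmetric walk $X$ whose variance is of order $s$. Using $X$ at $x$ and $-X$ at $y$,
$$Q_sg_u(x)-Q_sg_u(y)-\lambda_0(x-y)\le\lambda_1E|r+2X|+\mu(u)E|r+2X|^\beta .$$
W.o.p. $|X|\le r/4$. By strict concavity the right side is therefore at most $\lambda_1r+\mu(u)r^\beta-c\,sr^{\beta-2}$. Since $sr^{\beta-2}\ge r^{1/2+3\delta/4}$, this gain absorbs both the error in (3.4) and the decrease allowed by (3.3).

If $t<r^{2-\delta/4}+1$, use (3.4) with $u=0$. Now $Q_tg_0$ is $(\mu,0,J)$-regular, and the margin $\iota r^\beta$ absorbs the same two terms. Induction over unit time intervals finishes the proof. □

For accessible $(U,J)$ and $1\le j\le100$, let $\mathcal H_j(U,J)$ consist of the states that are
$$(\mu_U+2j\iota,\ jU^{\delta^2}/100,\ J)\text{-regular on }\{|x|\le U^2(1-j/200)\}.$$
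These classes have the following properties.

- They lie in $\mathcal G_S(J)$ for every $S\in[U^\delta,U/2]$.
- They are closed under taking minima and adding integers.
- The index $j$ rises by at most one under a translation by at most $U^{3/2}$, under a change of heights by at most 1, and w.o.p. under the dynamics up to time $U$.
- A process started within distance 1 of $\mathcal G_U(J)$ is w.o.p. in $\mathcal H_1$ throughout $[U^{6\delta},U]$.

We apply only a few of these operations in succession. So we drop the index and call these states *tame* for $(U,J)$.

**4. Local perturbations.** In this section we assume $\mathbf E(S)$ for $S\in[T^{\delta^2},T/2]$, and prove (E3) and (E4) at scale $T$. The pair $(T,J_T)$ is accessible, and tameness refers to it. Put $t_0=T^{6\delta}$.

Define the influences
$$I^\pm_t(y,x;h)=|E_{h\pm\mathbf 1_y}h_t(x)-E_hh_t(x)|\le1,\qquad m^\pm_t(y;h)=\sum_xI^\pm_t(y,x;h).$$
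The bracket of the Doob martingales of $h_t(x)$ and $h_t(x')$ gives
$$\operatorname{Cov}_h(h_t(x),h_t(x'))=E_h\int_0^t\sum_{y,\pm}c^\pm_y(h_s)I^\pm_{t-s}(y,x;h_s)I^\pm_{t-s}(y,x';h_s)\,ds.\tag{4.1}$$

LEMMA 4.1. (a) *If tame states $h\le h'$ differ at finitely many sites, they are joined by an increasing chain of tame states in which each step raises one site by 1.*

(b) *Suppose $F$ changes negligibly when $h$ is altered only outside $\{|x|\le T^{3/2}/2\}$. Suppose also that $|F(h+\mathbf 1_y)-F(h)|\le k(y)$ for tame $h$ and $|y|\le T^{3/2}$. Then for tame $h,h'$ with $h(0)=h'(0)$, up to a negligible error,*
$$|F(h)-F(h')|\le\sum_{|y|\le T^{3/2}}k(y)|h(y)-h'(y)| .$$

PROOF. (a) The states $h'\wedge(h+j)$ reduce the problem to $h'\le h+1$. Among the sites where $h<h'$, choose $y$ minimizing $h(y)-Ky/2$. If $\eta(y)=K$, then $y-1$ is also such a site and has a smaller value. If $\eta(y+1)=0$, the same is true of $y+1$. Hence $y$ can be raised. Repeat this step.

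(b) Passing through $h\wedge h'$ and arguing as above, assume $h\le h'\le h+1$. By tameness there are $x_1<0<x_2$, with moduli in $[T^{3/2}/2,T^{3/2}]$, such that $\eta(x_1)<K$ and $\eta(x_2+1)>0$. Apply (a) to $h$ and $h'\wedge(h+\mathbf 1_{[x_1,x_2]})$. □

4.1. *Spreading.* For $S\in[T^\delta,T/4]$ and $s\le S$, take $D=D_S$ and define the error of the mean,
$$e_s(h)=E_h\bar h_s(0)-Q_s\bar h(0).$$
For tame $h$ and $|y|\le T^{3/2}$,
$$|P_Se_s(h+\mathbf 1_y)-P_Se_s(h)|\le k_S\big(y+b(S+s)\big),\tag{4.2}$$
where
$$k_S(z)=C\min\big\{S^{-1/2-2a+\theta},\ S^2(1+|z|/\sqrt S)^{-M}\big\}.$$
For the first bound, couple the two processes up to time $S$. They merge except with the probability in (E4), and otherwise (E1) bounds $e_s$. For the second bound, note that $P_Se_s=E\bar h_{S+s}(0)-Q_sE\bar h_S(0)$ and apply (E3) at scale $2S$. Splitting the sum at $|z|=S^{1/2+\theta}$ gives
$$\sum_zk_S(z)\le CS^{-2a+2\theta}.\tag{4.3}$$

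PROOF OF (E3). Take $S\asymp T^{1-\kappa}$ and $t_j=t_0+jS$. Write $I_t(x)=E[h'_t(x)-h_t(x)]$, and let $\|I_t\|$ be the sum in (E3). Finite speed gives $\|I_t\|\le Ct_0$ for $t\le t_0$. After $t_0$ both states are tame w.o.p. Lemma 4.1(a) and (E3) at scale $S$ then give $\|I_t\|\le Ct_0S^2$ for $t\le t_1$.

For $j\ge1$ and $s\le S$, the Markov property and (4.2) give
$$I_{t_j+s}(x)\le Q_sI_{t_j}(x)+\sum_yk_S\big(y-x+b(S+s)\big)I_{t_{j-1}}(y),$$
up to a negligible error. Sites beyond $T^{5/4}$ may be ignored by finite speed.

The weight $(1+|z|/\sqrt T)^M$ is submultiplicative, and each $Q_t$ with $t\le T$ costs a bounded factor in the weighted norm. For $|z|\ge S^{1/2+\theta}$ we have $1+|z|/\sqrt T\le2S^{-\theta}(1+|z|/\sqrt S)$. Hence the weighted sum of $k_S$ over $|z|\le T^2$ is at most $S^{-a}$. Iterating the recursion yields
$$\sup_{t\le T}\|I_t\|\le Ct_0S^2+C(T/S)S^{-a}\sup_{t\le T}\|I_t\| .$$
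The last term can be absorbed on the left, and $Ct_0S^2=o(T^2)$. □

4.2. *Merging.* Let $S_1$ be the least scale that is at least $T^\delta$.

LEMMA 4.2. *Let $h$ be tame and $|y|\le T^{3/2}$.*

(a) *$m^\pm_t(y;h)\le CS_1$ for $t\le T/2$, and $|m^\pm_t(y;h)-m^\pm_{t'}(y;h)|\le S_1^{-a}$ for $t,t'\in[S_1,T/2]$.*

(b) *If $B\subset[-T^{3/2},T^{3/2}]$ is an interval with $|B|\ge S_1^8$, and $u\in[T/4,T/2]$, then*
$$E_h\int_0^{S_1^4}\sum_{y\in B,\pm}c^\pm_y(h_s)\,m^\pm_{u-s}(y;h_s)^2\,ds\ge|B| .$$

PROOF. (a) The kernel $Q$ preserves total mass. So (4.2) and (4.3) give $|m^\pm_t-m^\pm_S|\le CS^{-2a+2\theta}$ for $t\in[S,2S]$. Sum over scales, and use finite speed for $t\le S_1$.

(b) Put $t=S_1^4$. Sum (4.1) over $x$ in the middle third of $B$ and over $|x'-x|\le\sqrt t$. By (E2) at scale $t$, the sum is at least $c|B|t$. Sites $y\notin B$ contribute negligibly, and influences are nonnegative. Therefore
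$$E_h\int_0^t\sum_{y\in B,\pm}c^\pm_y(h_s)\,m^\pm_{t-s}(y;h_s)^2\,ds\ge c|B|t .$$
The times with $t-s\le S_1$ contribute at most $C|B|S_1^3$. At the other times, (a) gives $m_{t-s}^2\le2m_{u-s}^2+2S_1^{-2a}$. □

PROOF OF (E4). Use the level coupling, and put
$$V_s=\sum_x(h'_s(x)-h_s(x)),\qquad\mathcal M_s=E[V_{T/2}\mid\mathcal F_s].$$
By Lemmas 4.1 and 4.2, $\mathcal M_s\le CS_1V_s$ w.o.p. for $s\ge t_0$, and $EV_s\le T^{C\delta}$ for $s\le T/2$.

Consider the times $s_k=t_0+kS_1^{50}\le T/4$, and let $n$ be their number. Call $k$ *thin* if at least half of $V_{s_k}$ comes from sites where the gap $h'-h$ is less than $2S_1^8$. Call $k$ *thick* if it is not thin and $V_{s_k}\le T^{3/4}$.

By (E3) and (E4) at scale $S_1^{50}$, a single raised site produces on average at most $S_1^{-10}$ discrepant sites after time $S_1^{50}$. Lemma 4.1(a) then gives, on tame states,
$$E[V_{s_{k+1}};\,k+1\text{ thin}\mid\mathcal F_{s_k}]\le4S_1^{-2}V_{s_k}\le V_{s_k}/2 .$$
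Apply this along a run of $l=[2\log_2T]$ indices. The probability that all are thin and the processes have not merged is at most $1/T$. Also $P\{V_{s_k}>T^{3/4}\}\le T^{-3/4+C\delta}$. Averaging over disjoint runs,
$$P\{h_T\ne h'_T\}\le T^{-3/4+C\delta}+\frac{Cl}{n}\sum_kP\{k\text{ thick}\}.\tag{4.4}$$

At a thick time, let $B$ be the union of all intervals of length at least $S_1^8$ on which the gap is at least $S_1^8$. Over a distance $r\le\sqrt T$ the gap changes by at most $6r^\beta+2T^{\delta^2}$. So a site with gap $g\ge2S_1^8$ lies in $B$, together with its neighborhood of radius $\min\{(g/24)^{1/\beta},\sqrt T\}$. Either $|B|\ge\sqrt T$, or $V_{s_k}\le C|B|^{1+\beta}$. In both cases
$$|B|\ge T^{-C\delta}V_{s_k}^{2/3}.$$

W.o.p. the gap stays positive on $B$ for a time $S_1^4$. During this time a jump of $h$ at $y\in B$ is not shared by $h'$, and it changes $\mathcal M$ by $m^\pm_{T/2-s}(y;h_s)$. By Lemma 4.2(b), the increment of $\mathcal M$ over this period has conditional variance at least $|B|/2$. By finite speed, w.o.p. $1+\mathcal M\le T^{C\delta}V_{s_k}$ throughout the period.

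The function $\phi(x)=(1+x)\log(1+x)$ satisfies
$$\phi(y)\ge\phi(x)+\phi'(x)(y-x)+\frac{(y-x)^2}{2(1+x\vee y)} .$$
Since $V_{T/2}\le T^3$ w.o.p., we have $E\phi(\mathcal M_{T/2})\le T^{C\delta}$. Summing over the periods gives
$$\sum_kE\big[V_{s_k}^{-1/3};\,k\text{ thick}\big]\le T^{C\delta}.$$
Together with $\sum_kEV_{s_k}\le nT^{C\delta}$, Hölder's inequality gives $\sum_kP\{k\text{ thick}\}\le n^{1/4}T^{C\delta}$. Now (4.4) is at most $T^{-3/4+C\delta}\le T^{-3/4+\theta}$. □

**5. The mean and the covariance.** We finish the proof of Proposition 3.1. Let $S$ be the largest scale not exceeding $T^{1-\kappa}$, and put
$$N=T/S,\qquad\ell=S^{1/2+\theta},\qquad J^*=[-3T^{-1/4},3T^{-1/4}].$$
Unless stated otherwise, the parameters are $D_S$ and $\sigma_S$. We write $O^*(x)$ for a quantity bounded by $T^{C\theta}x$.

5.1. *A martingale decomposition.* Let $(U,J)$ be accessible, with $J\subset J^*$ and $T/64\le U\le S^2$. Start from $h\in\mathcal G_U(J)$. Let $t_0=U^{6\delta}$ and $t_j=t_0+jS$, with the last step shortened so that it ends at a given time $t\le U$. Put
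$$\zeta_j=h_{t_{j+1}}-E[h_{t_{j+1}}\mid\mathcal F_{t_j}],\qquad\mathsf e_j(x)=e_{t_{j+1}-t_j}(\tau_xh_{t_j}),\qquad u_j=t-t_{j+1}.$$
Telescoping gives
$$\bar h_t=Q_t\bar h+Q_{t-t_0}(\bar h_{t_0}-Q_{t_0}\bar h)+\sum_jQ_{u_j}\zeta_j+\sum_jQ_{u_j}\mathsf e_j.\tag{5.1}$$
The second term is $O(t_0)$ in every $L^q$. The same bound handles times $t\le t_0$ in all the estimates below.

The following hold w.o.p. at sites of modulus at most $U^{3/2}$.

- $|\mathsf e_j|\le S^{1/4-2a}$, by (E1).
- $|\zeta_j|\le S^{1/4+\delta}$. To see this, squeeze the tame state $h_{t_j}$ between two shifts of a rounded profile, as in Lemma 3.2, and apply Lemma 3.1.
- The conditional covariance of $\zeta_j(y)$ and $\zeta_j(y')$ is $\Gamma_{t_{j+1}-t_j}(y-y')+r_j(y,y')$, where

$$|r_j(y,y')|\le S^{1/2-a},\qquad|r_j(y,y')|\le S^{-900}\ \text{ if }|y-y'|>\ell.\tag{5.2}$$

The first bound in (5.2) is (E2). The second follows from (4.1), because (E3) makes one of the two influences at most $CS^{2-M\theta}$.

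The contribution of $r_j$ to the conditional variance of $Q_{u_j}\zeta_j(x)$ is at most $CS^{1/2-a}\min\{1,\ell/\sqrt{u_j}\}$. So these variances sum to at most $C\sqrt U$. The Burkholder–Rosenthal inequality [7] bounds the $L^q$ norm of a martingale by a constant times the $L^q$ norms of its conditional square function and its largest increment. Hence, for $|x|\le U^{5/4}$,
$$\Big\|\sum_jQ_{u_j}\zeta_j(x)\Big\|_q\le C_qU^{1/4}.\tag{5.3}$$

LEMMA 5.1. *Suppose $|w|\le1$ and $\|\sum_jQ_{u_j}\mathsf e_j(0)-wt\|_q\le C_qU^{1/4}$ for all $q$, all $t\le U$ and all $h\in\mathcal G_U(J)$. Then $\mathbf C(U,J)$ holds with this $w$.*

PROOF. Apply (5.1), (5.3) and Markov's inequality with large $q$ at integer times, for each translate of $\langle g\rangle$. W.o.p. no relevant site receives more than $\log^2U$ marks in a unit of time. □

If $U\le S^{1+a}$, the last sum in (5.1) is at most $CS^{1/4-a}$, so the lemma applies with $w=0$. Since $J^*\subset J_{T/128}$, induction on $U$ shows that $(U,J^*)$ is accessible for $T/64\le U\le S^{1+a}$. In particular, for $h\in\mathcal G_T$, $t\le T$ and $|x|\le T^{5/4}$,
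$$\|\bar h_t(x)-Q_t\bar h(x)\|_q\le C_qT^{1/4}.\tag{5.4}$$
By (3.1) this remains true for any $D$ within $T^{-a/2}$ of $D_S$. Our choice of $D_T$ will be of this kind, so (E5) follows.

LEMMA 5.2. *Let $T\le U\le T^{1+4\kappa}$, let $J\subset J^*$ have length at most $2U^{-1/4}$, and let $h\in\mathcal G_U(J)$. Take any $(D,\sigma)$ within $T^{-a/2}$ of $(D_S,\sigma_S)$, and $m$ points with $s_i\le U$ and $|x_i|\le U^{5/4}$. If $\Psi$ is 1-Lipschitz for the maximum norm on $\mathbf R^m$, then*
$$\Big|E\Psi\big((\bar h_{s_i}(x_i)-Q_{s_i}\bar h(x_i))_i\big)-E\Psi\big((\xi(s_i,x_i-bs_i))_i\big)\Big|\le Cm^3U^{1/4}T^{-a/30}.$$

PROOF. Use (5.1) with the finer step $S'\asymp T^{1-a/2}$, and measure heights in units of $U^{1/4}$. By (3.2), the parameters at scale $S'$ are within $CT^{-a/2}$ of $(D,\sigma)$. The drift, the initial period, the last partial steps and the change of $D$ in $Q\bar h$ together cost $O(T^{-a/9})$ per coordinate.

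What remains is a martingale in $\mathbf R^m$. Split (2.2) over the same time intervals into independent Gaussian vectors. By (5.2) and the local central limit theorem, the conditional covariances of the martingale increments differ from the Gaussian ones by a total of $O(T^{-a/2})$ per entry. The third absolute moments sum to $O((S'/U)^{1/4}T^\delta)=O(T^{-a/9})$.

Convolve $\Psi$ with a Gaussian of width $\gamma$, at cost $Cm\gamma$. Replace the increments by their Gaussian counterparts one at a time, beginning with the last. Taylor's formula bounds the total change by $Cm^3\gamma^{-2}T^{-a/9}$. Choose $\gamma=T^{-a/27}$. □

5.2. *Relaxation of the errors.* We study the two observables
$$F_1=S^{2a-1/4}e_S,\qquad F_2(h)=\tfrac13S^{a-1-\theta}\sum_{|x|\le\ell}\big\{\operatorname{Cov}_h(h_S(0),h_S(x))-\Gamma_S(x)\big\}.$$
Let $F$ be either one. It is bounded by 1 on $\mathcal G_S$, and it is unchanged when an integer is added to $h$. Put $G(h)=P_SF(\tau_{[2bS]}h)$. We first show that $G$ is close to a Lipschitz function of finitely many heights. For this step, tameness refers to the accessible pair $(4S,J_{4S})$.

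By (E4), raising one site of a tame state changes $G$ by at most $CS^{-3/4+\theta}$. By (E3), after time $S$ the discrepancies created by raising $y$ lie within $\ell$ of $y+bS$, except with probability $S^{-998}$. So raising a site with $|y+bS|>2\ell$ changes $F$ by at most $S^{-400}$; for $F_2$ this uses the Schwarz inequality. Applying (E3) once more, with Lemma 4.1(a), raising a site with $|y|>4\ell$ changes $G$ by at most $S^{-300}$. For tame $h,h'$ with $h(0)=h'(0)$, Lemma 4.1(b) now gives
$$|G(h)-G(h')|\le\Lambda S^{-1/4}\max_{|y|\le4\ell}|h(y)-h'(y)|+S^{-1},\qquad\Lambda=CS^{2\theta}.\tag{5.5}$$

Take the grid of multiples of $[\sqrt S/N^4]$ in $[-5\ell,5\ell]$. It has $O^*(N^4)$ points. Let $\|g\|_*$ be the maximum of $|g(y/\sqrt S)-g(0)|$ over this grid, and let $\hat h(z)=S^{-1/4}\bar h(z\sqrt S)$. Define
$$\Psi(g)=2\wedge\inf_{h\in\mathcal H_1(4S,J_{4S})}\big\{G(h)+\Lambda\|g-\hat h\|_*\big\}.$$
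This function is bounded by 2 and is $\Lambda$-Lipschitz. By (5.5) and regularity between grid points, $G(h)=\Psi(\hat h)+O^*(N^{-2})$ on $\mathcal H_1(4S,J_{4S})$.

For $1\le k\le\infty$ put
$$\Xi_k(z)=\sqrt\sigma\int_0^k\!\!\int\varphi_{Ds}(z-y)\,W(ds,dy),\qquad\Theta_k(\alpha_1,\alpha_2)=E\Psi\big(\alpha_1z+\tfrac12\alpha_2z^2+\Xi_k\big).$$
For $k=\infty$ only the increments of $\Xi_k$ are defined, and only they are needed. We use two Gaussian facts.

First, $\Xi_1$ has spectral density at least $c/(1+\omega^2)$, so its Cameron–Martin norm is dominated by the $H^1$ norm. After a cutoff outside the rescaled grid, $z$ and $z^2$ have norm $O^*(1)$. Thus all derivatives of $\Theta_k$ of order at most four are $O^*(1)$, uniformly in $k$ and $\alpha$. Moreover $\partial_2\Theta_k(0)=E[\Psi(\Xi_k)Y]$, for a Wiener integral $Y$ of norm $O^*(1)$ that does not depend on $k$.

Second, $\Xi_\infty-\Xi_k$ is independent of $\Xi_k$, and its $i$th derivative has standard deviation $Ck^{1/4-i/2}$. Since $\Psi$ is Lipschitz,
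$$|\Theta_k(\alpha)-\Theta_\infty(\alpha)|+|\partial_2\Theta_k(0)-\partial_2\Theta_\infty(0)|=O^*(k^{-1/4}),\tag{5.6}$$
$$\Theta_\infty(\alpha_1,0)=E\Theta_k(\alpha_1+Y_1,Y_2)+O^*(k^{-5/4}).\tag{5.7}$$
Here $Y_1,Y_2$ are the first two derivatives of $\Xi_\infty-\Xi_k$ at 0.

LEMMA 5.3. *Let $U,J,h$ be as in Lemma 5.2. For $j\ge2$, $t_j=t_0+jS\le U$ and $|x|\le4U$,*
$$EF(\tau_xh_{t_j})=\Theta_k(\alpha_1,\alpha_2)+O^*(N^{-2}+k^{-5/4}),$$
*where $k=t_{j-1}/S$, $x'=x-[2bS]$, and*
$$\alpha_1=S^{1/4}\nabla Q_{t_{j-1}}\bar h(x'),\qquad\alpha_2=S^{3/4}\Delta Q_{t_{j-1}}\bar h(x').$$

PROOF. The left side equals $EG(\tau_{x'}h_{t_{j-1}})$. W.o.p. $\tau_{x'}h_{t_{j-2}}\in\mathcal G_{4S}$, and therefore $\tau_{x'}h_{t_{j-1}}\in\mathcal H_1(4S,J_{4S})$. So $G$ can be replaced by $\Psi$. Lemma 5.2 and Gaussian scaling replace the fluctuation by $\Xi_k$, at cost $O^*(N^{14}T^{-a/30})\le N^{-2}$. By (3.1), replacing $Q_{t_{j-1}}\bar h$ by its quadratic Taylor polynomial at $x'$ costs $O^*(k^{-5/4})$. □

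5.3. *Use of the flux.* The next lemma ties the velocity at a finite scale to Assumption B.

LEMMA 5.4. *If $\mathbf C(U,\{\lambda\})$ holds with a given $w$, then $|w|\le\lambda^4+U^{-3/4+\delta}$.*

PROOF. Put $\rho'=\rho+\lambda$, $w'=w-f-b\lambda$ and $g=w'U+2U^{1/4+\delta/8}$. Cut time into steps of length $U$. Say that a step *fails at $z$* if, for some real $y$, some trajectory starts the step below $\rho'x+y$ on $[z-vU,z+vU]$ and ends it with $h(z)>\rho'z+y+g$. This event depends only on the marks of that step. It has negligible probability by Lemma 3.1 and finite speed.

Group the steps into rounds of $U^2$ steps, and cut space into blocks of length $U^4$. Fix a round $k$ and a block $i$. To each step that fails somewhere in this block or its two neighbors, assign a cost equal to $|w'|U$ plus the largest number of marks at a site of these three blocks during the step. Let $X_{k,i}$ be the total cost. Steps are independent, so $E\exp(X_{k,i}/U^2)\le2$.

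After round $k$, the maximum of $h-\rho'x$ on block $i$ exceeds its previous maximum on the three blocks by at most $U^2g+X_{k,i}$. Over $n$ rounds there are $3^n$ sequences of neighboring blocks, and the costs along each are independent. The expected maximal total cost is thus at most $nU^2\log6$. It follows that $\limsup t^{-1}Eh_t(0)\le w'+U^{-3/4+\delta}$ from the flat state of slope $\rho'$. The matching lower bound is proved in the same way. Compare with Assumption B. □

LEMMA 5.5. *Let $F=F_1$. If $1\le k\le N$, $\alpha_1=O^*(k^{-1/4})$ and $\alpha_2=O^*(k^{-3/4})$, then*
$$\Theta_k(\alpha_1,\alpha_2)=\alpha_2\,\partial_2\Theta_\infty(0)+O^*(1/k).$$

PROOF. We first show that
$$\Theta_\infty(iN^{-1/4},0)=O^*(1/N)\qquad\text{for }i=0,1,2,3.\tag{5.8}$$
Let $\lambda=iT^{-1/4}$, $J=\{\lambda\}$ and $\gamma=S^{1/4-2a}\Theta_\infty(iN^{-1/4},0)$. Put $U_1=2SN^4$ and $s=U_1^{6\delta}+SN^4$. By Lemma 5.3, (3.1) and (5.6), there is an absolute constant $C_1$ such that
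$$|P_se_S(h)-\gamma|\le\gamma':=S^{1/4-2a}T^{C_1\theta}/N\qquad\text{for all }h\in\mathcal G_{U_1}(J).$$
Let $U^*$ be the largest scale with $(U^*/S)\gamma'\le(U^*)^{1/4}$. Then $S^{1+2a}\le U^*\le S^{1+3a}$.

Suppose $(U,J)$ is accessible and $2U_1\le U\le U^*$. Consider (5.1) at scale $U$. Apart from the first $N^4+1$ steps and the last step, w.o.p.
$$\big|E[\mathsf e_j(x)\mid\mathcal F_{t_j-s}]-\gamma\big|\le\gamma' .$$
The variables $\mathsf e_j-E[\mathsf e_j\mid\mathcal F_{t_j-s}]$ are martingale differences along each residue class of $j$ modulo $N^4+1$. Therefore
$$\Big\|\sum_jQ_{u_j}\mathsf e_j(0)-\frac{\gamma t}S\Big\|_q\le C_q\Big(\frac US\gamma'+N^4\sqrt{U/S}\;S^{1/4-2a}\Big)\le C_qU^{1/4}.$$
By Lemma 5.1 and induction on $U$, $\mathbf C(U^*,J)$ holds with $w=\gamma/S$. Lemma 5.4 gives $|\gamma|\le S\lambda^4+S(U^*)^{-3/4+\delta}=O^*(\gamma')$. This proves (5.8).

Let $\pi_k$ be the cubic Taylor polynomial of $\Theta_k(\cdot,0)$ at 0. Then
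$$\Theta_k(\alpha)=\pi_k(\alpha_1)+\alpha_2\,\partial_2\Theta_k(0)+O^*(\alpha_1^4+|\alpha_1\alpha_2|+\alpha_2^2).\tag{5.9}$$
By (5.8) and interpolation at four points, the coefficient of degree $i$ in $\pi_\infty$ is $O^*(N^{i/4-1})$. So for $k\le N$ the polynomial $z\mapsto\pi_\infty(k^{-1/4}z)$ has coefficients $O^*(1/k)$. By (5.7) and (5.9), the same is true of $z\mapsto E\pi_k(k^{-1/4}z+Y_1)$.

On cubic polynomials, convolution with a Gaussian of bounded variance has a bounded inverse. Hence $z\mapsto\pi_k(k^{-1/4}z)$ also has coefficients $O^*(1/k)$. Insert this and (5.6) into (5.9). □

5.4. *Closing the induction.* Take $U=T$, $J=J_T$ and $h\in\mathcal G_T$.

PROOF OF (E1). Let $F=F_1$, and put
$$d=S^{-2a}\partial_2\Theta_\infty(0)=O^*(S^{-2a}),\qquad D_T=D_S+d .$$
For a full step with $j\ge2$, Lemmas 5.3 and 5.5 and (3.1) give
$$E\mathsf e_j(x)=dS\,\Delta Q_{t_{j+1}}\bar h(x)+O^*(S^{1/4-2a}/j).$$
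Here we also used the bound on third differences, to replace $\Delta Q_{t_{j-1}}\bar h(x')$ by $\Delta Q_{t_{j+1}}\bar h(x)$. Each of the remaining three steps contributes $O(S^{1/4-2a})$. Take expectations in (5.1) and use $Q_{u_j}Q_{t_{j+1}}=Q_t$:
$$E\bar h_t(0)=Q_t\bar h(0)+dt\,\Delta Q_t\bar h(0)+O^*(S^{1/4-2a}).$$
The first two terms add up to $Q_t\bar h(0)$ computed with $D_T$, with an error $O(d^2T^{1/4+\delta})$. The total error is $O^*(S^{1/4-2a})$. This is at most $T^{1/4-2a}$ because $\theta$ is small compared with $\kappa$. □

PROOF OF (E2). By finite speed we may take $|x|\le T^{5/4}$. By (5.3), the nonmartingale terms in (5.1) change the covariance by at most $CT^{1/4}NS^{1/4-2a}=o(T^{1/2-a})$. The martingale has covariance
$$\Gamma_{t-t_0}(x)+\sum_j\sum_{y,y'}Q_{u_j}(0,y)Q_{u_j}(x,y')\,Er_j(y,y').$$
The last two steps contribute $O(S^{1/2-a})$ to the sum. In the other steps, replace $Q_{u_j}(x,y')$ by $Q_{u_j}(x,y)$. By (5.2) the total cost is $CS^{1/2-a}\ell^2\sum_ju_j^{-1}=O^*(S^{1/2-a})$.

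Now let $F=F_2$ and $d'=3S^{\theta-a}\Theta_\infty(0)$. Lemma 5.3 and (5.6) give
$$\sum_{|y'-y|\le\ell}Er_j(y,y')=d'S+O^*\big(S^{1-a}(1+j)^{-1/4}\big).$$
Also $\sum_yQ_u(0,y)Q_u(x,y)=p_{2Du}(x)\le Cu^{-1/2}$. The sum over $j$ is therefore
$$d'\int_0^tp_{2Du}(x)\,du+O^*(S^{1/2-a}N^{1/4}),$$
and the error is $o(T^{1/2-a})$. Put $\sigma_T=\sigma_S+d'$. Replacing $t-t_0$ by $t$ and $D_S$ by $D_T$ costs $O(\sqrt{t_0}+|d|\sqrt T)$, which is also $o(T^{1/2-a})$. □

By (3.2), the new parameters are within $o(1)$ of $D_{T/2}$ and $\sigma_{T/2}$, so they lie in the required ranges. Proposition 3.1 is proved.

**6. Proofs of the theorems.**

6.1. *The initial scales.* We check that symmetric exclusion satisfies $\mathbf E(T)$ for all large $T$, uniformly in $\rho$, with $D=1$, $\sigma=\sigma_*$ and $f=b=0$. The right sides of (E1)–(E4) can be halved. In (E5) the deviation can be halved and the probability raised to $3/4$.

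Since $c_*^+-c_*^-=\Delta h(0)$, the mean solves the heat equation and $I^\pm_t(y,x)=p_t(x-y)$. This gives (E1) and (E3). The Doob martingale of $h_t(x)$ has bracket at most $C\sqrt t$ and jumps at most 1. This gives (5.4), and hence (E5).

For (E2), represent the particles by stirring on $\mathbf Z\times\{1,\dots,K\}$, where any two slots in adjacent columns are exchanged at rate $1/K$. Let $n_s(i)$ be the mean occupation of slot $i$. Covariances of distinct slots solve the equation of two stirred particles, with zero initial value and source $-K^{-1}(n_s(i)-n_s(j))^2$ on adjacent columns. The source is $O((1+s)^{-1})$. Two stirred particles are in adjacent columns at time $u$ with probability $O((1+u)^{-1/2})$. So these covariances are $O(s^{-1/4})$. Together with (3.1), this yields
$$E[c_y^+(h_s)+c_y^-(h_s)]=\sigma_*+O(T^\delta s^{-1/4}).$$
Now (4.1) gives (E2) with error $CT^{1/4+\delta}$.

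For (E4), Lemma 3.2 applies because it needs only (E5). The area $V_s$ is itself a martingale. The rate of its bracket is at least $1/K$ times the number of discrepant sites at which $h_s$ can move. Each interval of discrepancy contains such a site, by the proof of Lemma 4.1. A site cannot move only if $\eta(y)=\eta(y+1)\in\{0,K\}$, and a tame state has no such run longer than $T^\delta$. So w.o.p., after time $T^{6\delta}$, the rate is at least $T^{-C\delta}(V_s\wedge T^{3/4})^{2/3}$. The argument with $\phi$ and Hölder's inequality in Section 4.2 gives the bound $T^{-3/4+C\delta}$.

Now fix a large $T_0\ge T_*$, and consider rates satisfying Assumptions A–C. Their drift differs from $\Delta h$ by at most $2\varepsilon$. Assumption B with $\lambda=0$ and $\lambda=\varepsilon^{1/4}$ therefore gives $|f|\le2\varepsilon$ and $|b|\le5\varepsilon^{3/4}$.

As $\varepsilon\to0$, the process, and a level-coupled pair, agree with their exclusion counterparts in any fixed space-time box with probability tending to 1. This is uniform in the initial state, and finite speed controls the remaining tails. So we can choose $\varepsilon=\varepsilon(K,R,\rho_*)$ such that $\mathbf E(S)$ holds, with $D=1$ and $\sigma=\sigma_*$, at the finitely many scales $S\in[T_0^{\delta^3},T_0]$.

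By (3.2), the parameters at later scales stay within $CT_0^{-a}$ of these values. If $T_0$ is large enough, Proposition 3.1 then gives $\mathbf E(T)$ for every $T\ge T_0$. Define $D=\lim D_T$ and $\sigma=\lim\sigma_T$. The convergence has rate $T^{-a}$, so (5.4) and Lemma 5.2 hold with these limits for all large $T$.

6.2. *Proof of Theorem 2.1.* Fix a macroscopic time horizon, and choose a scale $T\asymp n$ that covers it. By (2.1) and a union bound, $h^n_0\in\mathcal G_T$ w.o.p. Condition on $h_0^n=h\in\mathcal G_T$, and put
$$X(t,x)=(\bar h_t-Q_t\bar h)([x+bt]).$$
By Lemma 5.2, the finite-dimensional distributions of $n^{-1/4}X(nt,\sqrt n\,x)$ converge to those of $\xi$, uniformly in $h$.

For tightness we show that, for $t,t',|x|,|x'|\le T$,
$$\|X(t,x)-X(t',x')\|_q\le C_q\big(|t-t'|^{1/4}+|x-x'|^{1/2}+T^{7\delta}\big).\tag{6.1}$$
Let $B(u,u')=\bar h_{u'}-Q_{u'-u}\bar h_u$. Tameness and (5.4) at the appropriate smaller scale bound its $L^q$ norm by $C_q((u'-u)^{1/4}+T^{6\delta})$. With $r=|x-x'|+1$ and times truncated at 0,
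$$\bar h_t-Q_t\bar h=B(t-r^2,t)+\sum_{i\ge0}Q_{2^ir^2}B(t-2^{i+1}r^2,\,t-2^ir^2).$$
The kernels $Q_s$ from two points at distance $r$ differ by at most $Cr/\sqrt s$ in $\ell^1$. This proves the spatial part of (6.1). The temporal part follows from $B(0,t+s)=B(t,t+s)+Q_sB(0,t)$.

Apply Kolmogorov's criterion on a space-time grid of mesh $T^{1/8}$, where the last term of (6.1) is dominated by the others. W.o.p. the oscillation within each cell is $O(T^{1/8})$. So the convergence to $\xi$ is locally uniform.

Finally, by (2.1) and the local central limit theorem,
$$n^{-1/4}Q_{nt}\bar h^n_0([nbt+\sqrt n\,x])\ \Longrightarrow\ \varphi_{Dt}*Z_0(x)$$
locally uniformly. The two limits are independent because the first convergence was uniform in the initial state. □

6.3. *Proof of Theorem 2.2.* Start from $[\rho x]$, whose translates all lie in every $\mathcal G_T$. By Lemma 3.2, a process started in $\mathcal G_{2S}$ is w.o.p. in $\mathcal G_S$ at all times in $[S/2,2S]$. Any $t\ge T$ is a sum of one such duration for each $S$ in a finite list $T,2T,\dots,2^kT$. Descending through these scales gives $P\{\tau_xh_t\notin\mathcal G_T\}\le C_qT^{-q}$ for all $t\ge T$ and all $x$.

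Let $\nu$ be a weak limit point of space-time averages of the law of the increments. It is stationary and translation invariant. Since $\mathcal G_T$ is a cylinder event, $\nu(\mathcal G_T^c)$ is negligible. In particular, $\nu$ has density $\rho$.

To study increments over a distance $L$ under $\nu$, look at the stationary process at time $T$. By (3.1), the linear part contributes at most $CLT^{\delta-1/4}$. Taking $T\asymp L^3$ in (6.1) proves (2.1).

Next take $T\asymp L^{2+\kappa}$. Then the linear part and the error in Lemma 5.2 are both $o(\sqrt L)$. The process $L^{-1/2}\{\xi(T,Lx)-\xi(T,0)\}$ converges to Brownian motion with variance $\sigma/(2D)=\chi$. This identifies $Z_0$. Theorem 2.1 and the covariance in Corollary 2.1, with $v_0=\chi$, give the last claim. □

6.4. *Proof of Theorem 2.3.* If $|\rho-\rho'|\le T^{-1/4}$, the test state used for (3.2) belongs to $\mathcal G_T$ at both densities. The same comparison gives $|D(\rho)-D(\rho')|\le C|\rho-\rho'|^{4a}$.

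Let $u$ be smooth, with bounded derivatives of positive order and slopes in $[\rho_*,K-\rho_*]$. Suppose $u_t\ge D(u_x)u_{xx}+\gamma$ for some $\gamma>0$, and put $\phi_t(x)=nu(t/n^2,x/n)$. Choose $T$ with $T^{3/4-\delta/4}\asymp n$. Let
$$L=T^{1/2+\delta/8},\qquad\Lambda=T^{1/4+\delta/8},\qquad\psi_t(x)=\phi_0(x)+\frac tn\big(D(u_x)u_{xx}\big)(0,x/n).$$
We claim that if $h_0\le\phi_0$ on $[-2T^2,2T^2]$, then w.o.p.
$$h_t(0)\le\psi_t(0)+3\Lambda\qquad\text{for all }t\le T.\tag{6.2}$$

For each site $|z|\le T^2$, work at density $\rho_z=u_x(0,z/n)$. The function
$$g_z(x)=\phi_0(z)-\rho_zz+\Lambda+\Big(\frac{u_{xx}(0,z/n)}{2n}+\frac{10\Lambda}{L^2}\Big)\min\{(x-z)^2,4L^2\}$$
is a $(T,J_T)$-profile, because $L^{2-\beta}=o(n)$. Let $h^z$ start from its rounding. Then $h_0\le h^z_0$ on $[z-L,z+L]$. By Lemma 3.1, Taylor's formula and the Hölder continuity of $D$, w.o.p.
$$\big|h^z_t(x)-\psi_t(x)-\Lambda\big(1+10(x-z)^2/L^2\big)\big|\le2\Lambda\qquad\text{for }|x-z|\le L,\ t\le T .$$
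Thus $h^x_t(x)\le\psi_t(x)+3\Lambda$, while $h^z_t(x)\ge\psi_t(x)+8\Lambda$ on the boundary layer $L-R\le|x-z|\le L$.

Suppose that at an integer time $k$ we have $h\le h^z$ on $[z-L,z+L]$ for all $|z|\le T^2-kL$. W.o.p. no height changes by more than $\log^2T$ in the next unit of time. The margin $5\Lambda$ therefore keeps $h<h^z$ on the boundary layers for $|z|\le T^2-(k+1)L$. Attractiveness preserves the order inside them. Induction on $k$ proves (6.2).

Since $\Lambda=o(T/n)$, we have $\psi_T+3\Lambda\le\phi_T$. Iterate (6.2) $O(n^2/T)$ times on a window of polynomial size. If $h_0\le\phi_0$ on $\mathbf Z$, this gives $h_{n^2t}([nx])\le nu(t,x)+o(n)$ w.o.p. Strict subsolutions give lower bounds in the same way.

It remains to produce barriers. Mollify $u_0$ with error at most $\gamma/2$, and add $\pm\gamma\sqrt{1+x^2}$. Solve $u_t=\tilde D(u_x)u_{xx}$ from these data, where $\tilde D$ is a smooth approximation of $D$. The solutions have bounded derivatives of positive order on finite time intervals [14]. By the maximum principle their slopes stay in the initial range, and $u_t$ and $u_{xx}$ are bounded independently of $\tilde D$. If $\tilde D$ is close enough to $D$, adding $\pm2\gamma t$ gives a strict supersolution and a strict subsolution.

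With probability tending to 1 these barriers enclose the initial height. Spatially Lipschitz viscosity sub- and supersolutions of the equation satisfy the comparison principle [9]. By this and the stability of viscosity solutions, both barriers converge to $u$ as $\gamma\to0$. □
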